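\documentclass[11pt]{article}
\usepackage[margin=2.9cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dto}{\rightsquigarrow}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\osc}{osc}

\title{Empirical Optimal Transport Maps at a Point:\\
Limit Laws in Every Dimension and Confidence Regions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
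\noindent The optimal transport map from a reference law to an empirical
measure is the multivariate counterpart of the sample quantile function. We
determine its limit distribution at a fixed point in every dimension $d\ge2$,
for smooth positive densities on smooth convex domains and without any
regularization. In the plane the rate is $\sqrt{n/\log n}$, the limit is
Gaussian and a Bahadur representation holds. For $d\ge3$ the rate is $n^{1/d}$
and the limit is neither Gaussian nor stable. Up to an explicit matrix, it is
the displacement in the optimal allocation of Lebesgue measure to a Poisson
process. Here convergence holds in total variation at a polynomial rate. The
results give asymptotically exact confidence ellipsoids and persist when an
affine cost parameter is estimated from the data.

\noindent The proofs have two ingredients. The first is a stability estimate in
uniform norm, which also gives the sharp uniform rate $(\log n/n)^{1/d}$ for
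$d\ge3$. The second is a deterministic rigidity theorem for monotone
allocations to a common point set.
\end{abstract}

\noindent{\small\emph{Key words and phrases.} Optimal transport map,
multivariate quantile, limit distribution, Poisson allocation.\\
\emph{MSC 2020 subject classification.} Primary: 60F05, 62E20; Secondary:
49Q22, 60G55, 62G15.}

\section{Introduction}

Optimal transport (OT) maps have become a standard way to extend order-based
statistics to several dimensions. The map from a reference law to the law of
the data serves as a quantile function (Chernozhukov et al., 2017; Hallin et
al., 2021), and its inverse underlies multivariate rank tests (Ghosal and Sen,
2022).

Let $\mu,\nu$ be compactly supported probability measures on $\RR^d$, with
$\mu$ absolutely continuous. By Brenier (1991), the cost
$\int|x-S(x)|^2\dd\mu(x)$ has a unique minimizer among maps with
$S_\#\mu=\nu$, and it is the gradient $T=\nabla\varphi$ of a convex function.
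Given independent $Y_1,\dots,Y_n\sim\nu$ with empirical measure $\nu_n$, let
$T_n=\nabla\varphi_n$ be the OT map from $\mu$ to $\nu_n$. If $d=1$ and $\mu$
is uniform on $[0,1]$, then $T_n(x)$ is the sample $x$-quantile. It is
asymptotically normal at rate $\sqrt n$ and has a linear representation
(Bahadur, 1966). We ask what replaces these facts for $d\ge2$, that is, we seek
the rate $r_n$ and the limit law of
\begin{equation}\label{eq:goal}
 r_n\big(T_n(x)-T(x)\big)\qquad\text{for fixed }x .
\end{equation}

Much more is known about the OT \emph{value}; see del Barrio et al.\ (2025) for
a survey. Population-centered limits were derived by Hundrieser et al.\ (2022).
They were extended to estimated costs by Hundrieser, Mordant, Weitkamp and Munk
(2023), where the optimal plan appears as the derivative of the value with
respect to the cost. Null limits on the torus were obtained by Feng and Mordant
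(2026) and Feng (2026).

For the map, the available limit theorems involve discreteness, smoothing or
averaging. Sadhu et al.\ (2024) treat finitely supported $\nu$. Manole et al.\
(2023) prove pointwise normality after replacing $\nu_n$ by a kernel density
estimator on the torus. For $T_n$ itself, $L^2$ rates are known (Manole et al.,
2024). Kono (2026) proves central limit theorems for integral functionals of
$T_n$ in low dimensions and shows that $T_n-T$ has no nonzero weak limit in
$L^2$. Closest to \eqref{eq:goal} is the work of Gonz\'alez-Sanz et al.\
(2026). They compute the influence function of $T(x)$, show that it is not
square integrable, and conjecture a pointwise expansion in terms of it.

A second line of work concerns matching to the uniform measure. The
linearization proposed by Caracciolo et al.\ (2014) was justified in dimension
two for the cost by Ambrosio, Stra and Trevisan (2019), and for the map, in
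$L^2$, by Ambrosio, Glaudo and Trevisan (2019). Goldman, Huesmann and Otto
(2021) developed a large-scale regularity theory, from which Goldman and
Huesmann (2022) derived Gaussian limits for averaged displacements in
dimensions two and three. Huesmann and Sturm (2013) constructed the optimal
allocation of Lebesgue measure to a Poisson process for $d\ge3$. On the uniform
torus a fixed point is equivalent to a random one, so averaged results carry
pointwise information. This symmetry is absent for general $\mu$ and $\nu$, and
to our knowledge the limit of \eqref{eq:goal} has remained open for every
$d\ge2$.

We solve this problem for smooth densities. Let $f$ be the density of $\mu$ and
put
\begin{equation}\label{eq:Sigma}
 H=\nabla^2\varphi,\qquad \Sigma(x)=f(x)^{-2/d}\,(\det H(x))^{1/d}\,H(x).
\end{equation}
At every interior point $x$ of the support of $\mu$, Theorems~\ref{thm:high}
and~\ref{thm:two} show that
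\begin{align*}
 n^{1/d}\big(T_n(x)-T(x)\big)&\dto\Sigma(x)^{1/2}Z_d &&\text{if }d\ge3,\\
 \sqrt{n/\log n}\,\big(T_n(x)-T(x)\big)&\dto
 \mathcal N\big(0,\Sigma(x)/(8\pi)\big)&&\text{if }d=2 .
\end{align*}
Here $Z_d$ is the Poisson point to which the optimal allocation sends the
origin. Its law depends only on $d$, and its tails decay like $\exp(-ct^d)$.
The expansion by the influence function turns out to be valid for $d=2$ and to
fail for $d\ge3$.

The main difficulty for $d\ge3$ is that $T_n(x)$ is decided at the scale of the
gaps between sample points, where linearization breaks down, while it depends
in principle on the whole sample. We first bound $T_n-T$ uniformly, by
combining a localized duality inequality with the linearized
Monge--Amp\`ere equation. We then prove that two monotone allocations to the
same points must nearly agree at the center of a large ball, provided that
their potentials differ sublinearly on that ball. This lets us replace the
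sample by a Poisson process near $T(x)$.

Several ideas are borrowed. Passing from $L^2$ to $L^\infty$ by monotonicity
goes back to Bouchitt\'e et al.\ (2007), and its combination with harmonic
approximation to Goldman, Huesmann and Otto (2021). The iteration in the
rigidity proof is modeled on large-scale Lipschitz estimates in homogenization
(Avellaneda and Lin, 1987). Isoperimetry on the cells of a semidiscrete problem
was used by Kitagawa et al.\ (2019), and Feng (2026) studies the cost through a
random walk on these cells.

\paragraph*{Outline}
Section~\ref{sec:main} states the results and Section~\ref{sec:ass} discusses
their scope. Section~\ref{sec:app} treats confidence regions and estimated
costs. Section~\ref{sec:rig} presents the rigidity theorem, and
Section~\ref{sec:proofs} proves the main results. The remaining proofs are in
the appendices.

\paragraph*{Notation}
We write $B(x,r)$ for a ball, $B_r=B(0,r)$, and $\osc_Ew=\sup_Ew-\inf_Ew$. A
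dyadic number is an integer power of $2$. The $\infty$-Wasserstein distance is
$W_\infty$, and $\dto$ is weak convergence. The constants $c,C$ and those
implicit in $\lesssim$ may depend on $d$, $\mu$, $\nu$ and the fixed evaluation
points. In Section~\ref{sec:rig} and Appendix~\ref{app:rig} they depend only on
$d$.

\section{Main Results}\label{sec:main}

\subsection{Preliminaries}

Throughout, $d\ge2$ and the following holds.
\begin{enumerate}[label=\textbf{(Reg)},leftmargin=1.5cm]
\item The sets $\X,\Y\subset\RR^d$ are open, bounded and convex with $C^\infty$
boundary. The measures $\mu$ on $\X$ and $\nu$ on $\Y$ have densities $f$ and
$g$ that are positive and $C^\infty$ on $\overline\X$ and $\overline\Y$.
\end{enumerate}
Then $T\colon\overline\X\to\overline\Y$ is a $C^\infty$ diffeomorphism and $H$
is uniformly positive definite (Caffarelli, 1992, 1996; Chen et al., 2021,
Theorem~1.1; and Schauder estimates). On the boundary of a cell, $T_n(x)$
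denotes any measurably chosen sample point in $\partial\varphi_n(x)$.

Put $A=fH^{-1}$. Let $G$ be the Neumann function of
$-\operatorname{div}(A\nabla\,\cdot\,)$ on $\X$, so that
$\int_\X A\nabla_zG(z,x)\cdot\nabla w(z)\dd z=w(x)-|\X|^{-1}\int_\X w$ for
Lipschitz $w$. It obeys the classical bounds (Krasovskii, 1967)
\begin{equation}\label{eq:green}
 |\nabla_x^jG(z,x)|\lesssim|x-z|^{2-d-j},\qquad j=1,2 .
\end{equation}
Up to centering, the influence function of $T(x)$ is
$I_x(y)=\nabla_xG(T^{-1}(y),x)$. Finally, set
\[
 \delta_n=(\log n/n)^{1/d}\quad(d\ge3),\qquad
 \delta_n=\log n/\sqrt n\quad(d=2).
\]

\subsection{Uniform Rate and the Poisson Allocation}

\begin{thm}[Uniform rate]\label{thm:unif}
For every $\beta>0$ there is $C$ such that
\[
 \PP\Big(\sup_{x\in\X}|T_n(x)-T(x)|>C\delta_n\Big)\le Cn^{-\beta}.
\]
If $d\ge3$, the supremum exceeds $c\delta_n$ with probability tending to one.
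\end{thm}

To describe the pointwise limit, let $\Pi$ be a Poisson process of unit
intensity on $\RR^d$. Let $\varphi^L$ be the Brenier potential from the uniform
law on $B_L$ to the uniform law on $\Pi\cap B_L$, normalized by
$\varphi^L(0)=0$. If $\Pi\cap B_L$ is empty, put $\varphi^L=0$.

\begin{thm}[Poisson allocation]\label{thm:poisson}
Let $d\ge3$. Almost surely, $\varphi^L$ converges locally uniformly along
dyadic $L\to\infty$ to a convex function $\varphi^\infty$, which is
differentiable at $0$. Its gradient sends a set of unit volume to each point of
$\Pi$, and it is the optimal allocation of Huesmann and Sturm (2013). The
vector $Z_d=\nabla\varphi^\infty(0)$ has a rotation invariant, absolutely
continuous law, and
\[
 \exp(-|B_1|t^d)\le\PP(|Z_d|>t)\le C\exp(-ct^d),\qquad t>0 .
\]
\end{thm}

\subsection{Pointwise Distributional Limits}

\begin{thm}[Limit law for $d\ge3$]\label{thm:high}
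Let $d\ge3$ and let $x_1,\dots,x_p\in\X$ be distinct. There is $c=c(d)>0$ such
that the total variation distance between the law of
\[
 \Big(n^{1/d}\,\Sigma(x_i)^{-1/2}\big(T_n(x_i)-T(x_i)\big)\Big)_{i=1}^p
\]
and the law of $p$ independent copies of $Z_d$ is $O(n^{-c})$.
\end{thm}

\begin{thm}[Limit law for $d=2$]\label{thm:two}
Let $d=2$. For every $x\in\X$,
\begin{equation}\label{eq:bahadur}
 T_n(x)-T(x)=\int I_x\dd(\nu_n-\nu)+O_\PP\Big(\frac{\log\log n}{\sqrt n}\Big).
\end{equation}
For distinct $x_1,\dots,x_p\in\X$, the vectors
$\sqrt{n/\log n}\;\Sigma(x_i)^{-1/2}(T_n(x_i)-T(x_i))$ converge jointly in law
to independent copies of $Z_2\sim\mathcal N(0,\Id/(8\pi))$.
\end{thm}

\begin{rmk}
We record three consequences.
\begin{enumerate}[label=$(\roman*)$]
\item For $d\ge3$, the tail bounds show that $Z_d$ is neither Gaussian nor
stable.
\item For $d\ge3$, no expansion like \eqref{eq:bahadur} holds with remainder
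$o_\PP(n^{-1/d})$. Indeed, the leading singularity of $I_x$ is homogeneous of
degree $1-d$ at $T(x)$. Hence $n^{1/d}\int I_x\dd(\nu_n-\nu)$ has a stable
limit of index $d/(d-1)<2$, whereas $Z_d$ has finite variance.
\item The estimate behind Theorem~\ref{thm:unif} is deterministic. Let $\nu'$
be any probability measure on $\overline\Y$ with $D=W_\infty(\nu',\nu)$ small.
By \eqref{eq:zeta} and Proposition~\ref{prop:sup}, the OT map $T'$ from $\mu$
to $\nu'$ satisfies $\|T'-T\|_\infty\lesssim D\log(1/D)$.
\end{enumerate}
\end{rmk}

\section{Discussion of Assumptions}\label{sec:ass}

Assumption \textbf{(Reg)} does not relate $\mu$ to $\nu$, so the results cover
both $\mu=\nu$ and $\mu\ne\nu$. Smoothness up to the boundary enters through
the regularity of $T$ and the bounds \eqref{eq:green}. The uniform law on a
ball is an admissible reference. The spherical uniform law of Hallin et al.\
(2021) is not, because its density is singular at the origin.

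The reference measure is kept continuous. This is used in the rigidity theorem,
where a change of potentials moves the walls between cells, and our proof does
not extend to matchings between two finite sets. We also do not claim that the
rate in Theorem~\ref{thm:unif} is sharp for $d=2$.

\section{Applications}\label{sec:app}

The proofs for this section are in Appendix~\ref{app:app}.

\subsection{Confidence Regions for Multivariate Quantiles}

Since $f$ is known, the only nuisance parameter in the limit is $H(x)$. Choose
$\eps_n\to0$ with $\delta_n/\eps_n\to0$. Let $\hat H$ be the symmetric part of
the matrix with columns $(T_n(x+\eps_ne_j)-T_n(x))/\eps_n$, and define
$\hat\Sigma$ by inserting $\hat H$ into \eqref{eq:Sigma}. Put $r_n=n^{1/d}$ if
$d\ge3$ and $r_n=\sqrt{n/\log n}$ if $d=2$.

\begin{cor}[Confidence ellipsoids]\label{cor:ci}
Let $x\in\X$ and $\gamma\in(0,1)$, and let $q$ be a $(1-\gamma)$-quantile of
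$|Z_d|$. Then
\[
 \PP\Big(r_n\big|\hat\Sigma^{-1/2}\big(T_n(x)-T(x)\big)\big|\le q\Big)
 \to1-\gamma .
\]
\end{cor}

For $d=2$ one has $q^2=\log(1/\gamma)/(4\pi)$. For $d\ge3$ we know no closed
form, but $q$ depends only on $d$ and $\gamma$ and can be simulated from
$\nabla\varphi^L(0)$.

\subsection{Estimated Costs}

When a model for an affine family is fitted, or the data are standardized, the
cost takes the form $c_n(x,y)=|x-\Theta_ny-b_n|^2$ with estimated $\Theta_n$
and $b_n$. Such estimation generally changes the limit law of the OT value
(Hundrieser, Mordant, Weitkamp and Munk, 2023). It does not change that of the
map. Suppose that $\Theta_n$ estimates an invertible matrix $\Theta$. After
replacing $Y_i$ by $\Theta Y_i$, we may take $\Theta=\Id$.

\begin{cor}[Estimated affine costs]\label{cor:cost}
Let $\Theta_n=\Id+O_\PP(n^{-1/2})$, with arbitrary dependence on the sample,
and let $\hat T_n$ be the OT map from $\mu$ to $\nu_n$ for $c_n$. Then
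$\|\hat T_n-T\|_\infty=O_\PP(\delta_n)$. For each $x\in\X$,
$\PP(\hat T_n(x)=T_n(x))\to1$ if $d\ge3$, and \eqref{eq:bahadur} holds for
$\hat T_n$ if $d=2$.
\end{cor}

\section{Rigidity of Monotone Allocations}\label{sec:rig}

This section is deterministic, and $\Pi\subset\RR^d$ is any locally finite set.
The proofs are in Appendix~\ref{app:rig}.

\begin{defn}
Let $1\le\ell\le R/100$. A convex function $\phi$ on $B_R$ is an
\emph{$(R,\ell)$-allocation to $\Pi$} if
\begin{enumerate}[label=$(\roman*)$]
\item $\nabla\phi(x)\in\Pi$ and $|\nabla\phi(x)-x|\le\ell$ for a.e.\
$x\in B_R$;
\item for each $y\in\Pi\cap B_{R/2}$, the cell $\{\nabla\phi=y\}$ has volume in
$[1-R^{-2},1+R^{-2}]$.
\end{enumerate}
\end{defn}

Fix a smooth radial probability density $\kappa$ supported in $B_1$. Put
$\kappa_\rho=\rho^{-d}\kappa(\cdot/\rho)$ and $w_\rho=w*\kappa_\rho$. The first
result says that the difference of two allocations is nearly harmonic. It is
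important that the error is linear in $\nabla w$.

\begin{lem}[Approximate harmonicity]\label{lem:harm}
Let $\phi_1,\phi_2$ be $(R,\ell)$-allocations to $\Pi$ and $w=\phi_1-\phi_2$.
Let $\ell\le\rho\le R'/8$ and $R'\le R/4$. There is a smooth field $F$ on
$B_{R'/4}$ with $|F|+R'|\nabla F|\lesssim(\osc_{B_R}w)/R'$ such that, for
$x\in B_{R'/4}$,
\[
 |\nabla w_\rho(x)-F(x)|\lesssim
 \ell\int_{B_{R'+\ell}}\frac{|\nabla w(z)|}{(\rho+|x-z|)^{d+1}}\dd z+\frac1R .
\]
\end{lem}

\begin{thm}[Rigidity]\label{thm:rig}
There are $\alpha\in(0,1/100)$ and $R_0$, depending only on $d$, with the
following property. Let $R\ge R_0$ and $\ell=R^\alpha$, and let $\phi_1,\phi_2$
be $(R,\ell)$-allocations to $\Pi$. Then
\[
 \osc_{B_R}(\phi_1-\phi_2)\le R^{5/6}\qquad\text{implies}\qquad
 \osc_{B_{2\ell}}(\phi_1-\phi_2)\le R^{-1/10}.
\]
\end{thm}

Some condition of sublinear growth is needed, since a translate
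$\phi_1(\cdot+h)$ is again an allocation to $\Pi$.

\section{Proofs of Main Results}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:unif}}\label{sub:unif}

Let $\nu'$ be any probability measure on $\overline\Y$, and let
$T'=\nabla\varphi'$ be the OT map from $\mu$ to $\nu'$. Write
\[
 \psi=\varphi'-\varphi,\qquad v=\nabla\psi,\qquad \delta=\|v\|_\infty,\qquad
 D=W_\infty(\nu',\nu).
\]
Fix a smooth probability density $k$ with compact support in $\X$. For $x\in\X$
and $0<\rho\le1/2$, let $k_{x,\rho}$ be the density of $(1-\rho)x+\rho U$ with
$U\sim k$. By convexity it has compact support in $\X$. Define
\begin{gather*}
 \bar\psi_\rho(x)=\int\psi\,k_{x,\rho},\qquad m_\rho(x)=\int v\,k_{x,\rho},\\
 \zeta_{x,\rho}=\int I_z\,k_{x,\rho}(z)\dd z,\qquad
 \Lambda_\rho(x)=\int\zeta_{x,\rho}\dd(\nu'-\nu).
\end{gather*}
Note that $\nabla\bar\psi_\rho=(1-\rho)m_\rho$. The function
$\vartheta=\zeta_{x,\rho}\circ T$ solves, componentwise, the conormal problem
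\begin{equation}\label{eq:adj}
 \int_\X A\nabla\vartheta\cdot\nabla w=\int_\X k_{x,\rho}\nabla w
 \qquad\text{for all Lipschitz }w .
\end{equation}
By \eqref{eq:green}, $|\vartheta(z)|\lesssim(\rho+|x-z|)^{1-d}$. Interior and
boundary Schauder estimates on balls of radius $c(\rho+|x-z|)$ around $z$ then
give
\begin{equation}\label{eq:zeta}
 |\nabla^j\zeta_{x,\rho}(y)|\lesssim(\rho+|y-T(x)|)^{1-d-j},\qquad j=0,1,2 .
\end{equation}

\begin{lem}[Linearization of local averages]\label{lem:lin}
If $\delta\le\rho\le1/2$, then
\[
 |m_\rho(x)-\Lambda_\rho(x)|\lesssim
 \int_\X\frac{|v(z)|^2}{(\rho+|x-z|)^{d+1}}\dd z\lesssim\frac{\delta^2}\rho .
\]
\end{lem}

\begin{proof}
With $\zeta=\zeta_{x,\rho}$ we have
$\Lambda_\rho(x)=\int(\zeta(T')-\zeta(T))\dd\mu$. Expand $\zeta$ along the
segment from $T(z)$ to $T'(z)$, which lies in $\overline\Y$. Since
$\nabla\zeta(T)=H^{-1}\nabla\vartheta$, the linear term is
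$\int A\nabla\vartheta\cdot\nabla\psi$, which equals $m_\rho(x)$ by
\eqref{eq:adj}. The remainder is bounded by \eqref{eq:zeta} with $j=2$, because
the segment has length at most $\rho$.
\end{proof}

\begin{prop}[Stability in uniform norm]\label{prop:sup}
There are $c,C>0$ such that the following holds. If $D\le\delta_0\le c$ and
$\|\Lambda_\rho\|_\infty\le\delta_0$ for all dyadic $\rho\in[\delta_0,1/2]$,
then $\delta\le C\delta_0$.
\end{prop}

\begin{proof}
Write $\X(x,r)=\X\cap B(x,r)$.

\emph{Step 1: from $L^2$ to $L^\infty$.} Choose a point $x$ of
differentiability with $|v(x)|\ge\delta/2$, and put $y=T'(x)$. Let $\eps$ be a
small constant. Consider the $z\in\X$ for which $T(z)$ is within $\eps\delta$
of the midpoint of $T(x)$ and $y$. They form a set of volume $\gtrsim\delta^d$,
and $|z-x|\asymp\delta$ on it. Monotonicity of $T'$ and strong monotonicity of
$T$ give, for a.e.\ such $z$,
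\[
 v(z)\cdot(z-x)\ge(y-T(z))\cdot(z-x)
 \ge(T(z)-T(x))\cdot(z-x)-2\eps\delta|z-x|\gtrsim\delta^2 .
\]
Hence
\begin{equation}\label{eq:L2Linf}
 \delta^{d+2}\lesssim\int_{\X(x,C\delta)}|v|^2 .
\end{equation}

\emph{Step 2: localized duality.} Take convex conjugates over $\overline\X$.
On $\overline\X\times\overline\Y$,
\[
 b(x,y):=\varphi(x)+\varphi^*(y)-x\cdot y\asymp|y-T(x)|^2 .
\]
Moreover $\varphi^*(y)-(\varphi')^*(y)\le\psi(x)+b(x,y)$, with equality if
$y=T'(x)$. Couple $X\sim\mu$ and $Y'\sim\nu'$ so that $|Y'-T(X)|\le D$. Let
$\eta\ge0$ be bounded and let $t\in\RR$. Integrating
$\eta\,(\varphi^*-(\varphi')^*-t)$ against $\nu'$, once through $T'(X)$ and
once through $Y'$, yields
\begin{equation}\label{eq:dual}
 \EE\big[\eta(T'(X))\,b(X,T'(X))\big]\le\EE\big[\eta(Y')\,b(X,Y')\big]
 +\EE\big[(\eta(Y')-\eta(T'(X)))(\psi(X)-t)\big].
\end{equation}
The choice $\eta=1$ and \eqref{eq:L2Linf} give $\delta^{d+2}\lesssim D^2$. Thus
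$\delta$ is small if $c$ is.

\emph{Step 3: closing the estimate.} We may assume $\delta>\delta_0$. We fix a
small constant $\theta$ below, and then a large constant $C_0$. Take a dyadic
$\rho\in[C_0\delta,2C_0\delta]$, and put
\[
 r=\rho/\theta,\qquad E=\sup_{x\in\X}r^{-d}\int_{\X(x,r)}|v|^2 .
\]
For $x\in\X$, let $\eta$ be a $(1/r)$-Lipschitz cutoff with values in $[0,1]$
that equals $1$ on $B(T(x),C_1r)$ and vanishes outside $B(T(x),2C_1r)$, where
$C_1=1+\operatorname{Lip}T$. Then $\eta(T')=1$ on $\X(x,r)$. Both $\eta(T'(X))$
and $\eta(Y')$ vanish unless $X\in\X(x,Cr)$. By \eqref{eq:dual} and
Cauchy--Schwarz,
\[
 r^{-d}\int_{\X(x,r)}|v|^2\lesssim D^2+\frac{D+\sqrt E}r
 \Big(r^{-d}\int_{\X(x,Cr)}|\psi-t|^2\Big)^{1/2}.
\]
Choose $t=\bar\psi_\rho(x)$. On $\X(x,Cr)$ we have
$|\bar\psi_\rho-t|\lesssim r\|m_\rho\|_\infty$. The identity
\[
 \bar\psi_\rho(z)-\psi(z)=\rho\int_0^1
 \EE\big[v(z+s\rho(U-z))\cdot(U-z)\big]\dd s
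\]
bounds the $L^2$ norm of $\bar\psi_\rho-\psi$ on that set by
$C\rho r^{d/2}\sqrt E$. Taking the supremum over $x$,
\[
 E\le C\big[D^2+(D+\sqrt E)(\|m_\rho\|_\infty+\theta\sqrt E)\big],
\]
with $C$ independent of $\theta$. Fixing $\theta$ small gives
$\sqrt E\lesssim D+\|m_\rho\|_\infty$.

Next, cover $\X$ by balls of radius $r$ with bounded overlap.
Lemma~\ref{lem:lin} and $E\lesssim\delta^2$ give
\[
 \|m_\rho\|_\infty\le\delta_0+C_\theta E/\rho\le\delta_0+C_\theta'\sqrt E/C_0 .
\]
Fixing $C_0$ large gives $E\lesssim\delta_0^2$. Now \eqref{eq:L2Linf} yields
$\delta^{d+2}\lesssim r^dE\lesssim\delta^d\delta_0^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unif}]
Take $\nu'=\nu_n$. Garc\'ia Trillos and Slep\v cev (2015, Theorem~1.1) treat
densities bounded above and below on a bounded Lipschitz domain. They show
that, with probability $1-O(n^{-\beta})$, one has
$D\lesssim(\log n/n)^{1/d}$ if $d\ge3$ and $D\lesssim(\log n)^{3/4}/\sqrt n$ if
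$d=2$. In both cases $D\lesssim\delta_n$.

Let $\rho\in[n^{-1/d},1/2]$ be dyadic. By \eqref{eq:zeta}, $\zeta_{x,\rho}$ is
bounded by $C\rho^{1-d}$. Its variance under $\nu$ is at most
$C\sigma_\rho^2$, where $\sigma_\rho^2=\rho^{2-d}$ for $d\ge3$ and
$\sigma_\rho^2=\log n$ for $d=2$. It is also $C\rho^{-d}$-Lipschitz in $x$.
Bernstein's inequality and a union bound over a net of polynomial size give
\begin{equation}\label{eq:bern}
 \|\Lambda_\rho\|_\infty\lesssim\sigma_\rho\sqrt{\frac{\log n}n}
 +\rho^{1-d}\frac{\log n}n
\end{equation}
for all such $\rho$, with probability $1-O(n^{-\beta})$. The right side is
$O(\delta_n)$ when $\rho\ge\delta_n$. Proposition~\ref{prop:sup} therefore
gives $\delta\lesssim\delta_n$. The bound extends to all subgradients, since
these are convex combinations of limits of gradients.

For $d\ge3$, the set $\Y$ contains of order $n/\log n$ disjoint balls of radius
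$c\delta_n$, each of mass at most $(\log n)/(2n)$. By the second moment method,
one of them contains no sample point with probability tending to one. If $y$ is
its center, then $|T_n-T|\ge c\delta_n$ at $T^{-1}(y)$.
\end{proof}

\subsection{Rescaling around a Point}

Fix $x\in\X$ and abbreviate $H=H(x)$. Put
\[
 a=f(x)(\det H)^{-1/2}=g(T(x))(\det H)^{1/2},\qquad s_n=(na)^{1/d},\qquad
 \xi(u)=x+H^{-1/2}u/s_n,
\]
where the two expressions for $a$ agree by the Monge--Amp\`ere equation. Define
\[
 \Pi_n=\big\{s_nH^{-1/2}(Y_i-T(x))\big\}_{i\le n},\qquad
 \tilde\varphi_n(u)=s_n^2\big[\varphi_n(\xi(u))-\varphi_n(x)
 -T(x)\cdot(\xi(u)-x)\big].
\]
Since $\Sigma(x)=a^{-2/d}H$, the vector to be studied is
\begin{equation}\label{eq:resc}
 n^{1/d}\Sigma(x)^{-1/2}(T_n(x)-T(x))=\nabla\tilde\varphi_n(0).
\end{equation}
On cell boundaries, the right side means the corresponding subgradient in
$\Pi_n$.

The intensity of $\Pi_n$ on $B_L$ is $1+O(L/s_n)$. By Le Cam's Poisson
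approximation, we can couple the sample with $\Pi$ so that
\begin{equation}\label{eq:couple}
 \PP(\Pi_n\cap B_L\ne\Pi\cap B_L)\lesssim L^{d+1}n^{-1/d}+L^{2d}/n .
\end{equation}
For finitely many distinct $x$ the regions involved are eventually disjoint.
The corresponding copies of $\Pi$ can then be taken independent.

Let $\varphi^{L,z}$ be defined like $\varphi^L$, with $B(z,L)$ in place of
$B_L$. Put $\ell_L=(\log L)^{1/d}$ for $d\ge3$ and $\ell_L=\log L$ for $d=2$.

\begin{lem}\label{lem:local}
\begin{enumerate}[label=$(\roman*)$]
\item With probability $1-O(1/n)$, the function $\tilde\varphi_n$ is an
$(R,C\ell_n)$-allocation to $\Pi_n$ for all
$R\in[(\log n)^{100},n^{1/(4d)}]$.
\item Fix $z$. With probability $1-O(1/L)$, the function $\varphi^{L,z}$ is an
$(R,C\ell_L)$-allocation to $\Pi$ for all $R\in[(\log L)^{100},L^{1/4}]$.
\end{enumerate}
If $d\ge3$, then on the same events and for the same $R$, each of these
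functions $\phi$ satisfies $\osc_{B_R}(\phi-|\cdot|^2/2)\le R^{5/6}/2$.
\end{lem}

\begin{proof}
Work on the event from the proof of Theorem~\ref{thm:unif}, with $\beta=1$.
Rescaling $\varphi$ in the same way as $\varphi_n$ gives a function with
gradient $u+O(R^2/s_n)$ on $B_R$. The displacement bound thus follows from
$\delta\lesssim\delta_n$. The same bound, valid on all of $\X$, shows that the
cell of a point of $\Pi_n\cap B_{R/2}$ lies in $B_R$. The integral of
$f(\xi(u))/f(x)=1+O(R/s_n)$ over this cell is $1$, which gives the volume
condition.

Let $d\ge3$ and take a dyadic $\rho\asymp\sqrt R\,n^{-1/d}$. We have
$\|\psi-\bar\psi_\rho\|_\infty\lesssim\rho\delta$. By Lemma~\ref{lem:lin} and
\eqref{eq:bern}, the oscillation of $\psi$ on $\xi(B_R)$ is at most a constant
times
\[
 \rho\delta+Rn^{-1/d}\big(\|\Lambda_\rho\|_\infty+\delta^2/\rho\big)
 \lesssim n^{-2/d}R^{3/4}\log n .
\]
After rescaling, the oscillation in the claim is
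$O(R^{3/4}\log n+R^3/s_n)=o(R^{5/6})$.

For $(ii)$, condition on the number $N$ of points in $B(z,L)$. With probability
$1-O(1/L)$, the common cell volume $|B_L|/N$ is $1+O(L^{-2/3})$. Given $N$, the
problem is a translated dilation of the one with $N$ observations and $\mu=\nu$
uniform on $B_1$. The preceding bounds apply to it.
\end{proof}

We also use an elementary consequence of convexity. Let $\phi_1,\phi_2$ be
convex with $\osc_{B(u,t)}(\phi_1-\phi_2)\le\eps$, and let $y\in\RR^d$.
Comparing difference quotients of step $t$ gives
\begin{equation}\label{eq:convex}
 |q-y|\le\eps/t+\operatorname*{ess\,sup}_{B(u,t)}|\nabla\phi_2-y|
 \qquad\text{for all }q\in\partial\phi_1(u).
\end{equation}

\subsection{Proof of Theorem~\ref{thm:poisson}}

Let $L$ be large and dyadic, $R=L^{1/4}$ and $\ell=R^\alpha$. By
Lemma~\ref{lem:local}, Theorem~\ref{thm:rig} applies to $\varphi^L$ and
$\varphi^{2L}$ with probability $1-O(1/L)$. Summing over dyadic scales,
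\begin{equation}\label{eq:cauchy}
 \PP\Big(\sup_{L'\ge L\text{ dyadic}}\ \sup_{B_{2\ell}}
 |\varphi^{L'}-\varphi^L|>CL^{-1/40}\Big)\lesssim1/L .
\end{equation}
The Borel--Cantelli lemma gives almost sure convergence to a convex function
$\varphi^\infty$. The gradients converge a.e.\ and $\Pi$ is closed. So
$\nabla\varphi^\infty$ lies in $\Pi$ wherever it exists.

By \eqref{eq:cauchy} and \eqref{eq:convex} with $t=1$, the following holds with
probability $1-O(1/L)$. For all dyadic $L'\ge L$ and for $L'=\infty$,
\begin{equation}\label{eq:disp}
 |q-u|\le C\ell_L\qquad\text{for all }u\in B_\ell,\
 q\in\partial\varphi^{L'}(u).
\end{equation}
Choosing $\log L\asymp t^d$ yields
\begin{equation}\label{eq:tail}
 \PP\Big(\operatorname*{ess\,sup}_{B_2}|\nabla\varphi^\infty|>t\Big)
 \le C\exp(-ct^d).
\end{equation}

Almost surely, \eqref{eq:disp} holds for all large dyadic $L$. Fix $y\in\Pi$
and such an $L$, large compared with $|y|$. For $L'\ge L$, the cell of $y$
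under $\varphi^{L'}$ lies in $B(y,3C\ell_L)$. Indeed, if it contained a point
$y+te$ with $|e|=1$ and $t>2C\ell_L$, monotonicity would give
$(q-y)\cdot e\le0$ for every subgradient $q$ at $y+2C\ell_Le$. This contradicts
\eqref{eq:disp}. As $\Pi$ is discrete, the indicators of these cells converge
a.e. By dominated convergence, the limiting cell has volume one.

For fixed $z$, Theorem~\ref{thm:rig} also applies to $\varphi^L$ and
$\varphi^{L,z}$, so they have the same limit in probability. This means that
$\nabla\varphi^\infty$ commutes with translations of $\Pi$. It commutes with
rotations by construction. Stationarity and Fubini's theorem show that
$\varphi^\infty$ is almost surely differentiable at $0$, and that $Z_d$ has a
rotation invariant law.

Since $Z_d\in\Pi$, its law does not charge Lebesgue null sets, and
$\PP(|Z_d|>t)\ge\PP(\Pi\cap B_t=\emptyset)$. The upper tail bound is
\eqref{eq:tail}. The identification with the allocation of Huesmann and Sturm
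is not used elsewhere and is proved in Appendix~\ref{app:HS}.\qed

\subsection{Proof of Theorem~\ref{thm:high}}

Take a dyadic $L\asymp n^{1/(2d(d+1))}$ and $R=L^{1/4}$, and use the coupling
\eqref{eq:couple}. By Lemma~\ref{lem:local}, outside an event of polynomially
small probability, $\tilde\varphi_n$ and $\varphi^L$ are
$(R,R^\alpha)$-allocations to $\Pi$ that satisfy the hypothesis of
Theorem~\ref{thm:rig}. Together with \eqref{eq:cauchy}, this gives
$c_1=c_1(d)\in(0,1)$ such that, with $t=n^{-c_1}$,
\[
 \PP\big(\osc_{B_1}(\tilde\varphi_n-\varphi^\infty)>t^2\big)\lesssim t .
\]
We exclude three further events.
\begin{itemize}
\item The supremum in \eqref{eq:tail} exceeds $\log n$. This has probability
$O(1/n)$.
\item Two points of $\Pi\cap B_{2\log n}$ are within distance $t$. This has
probability $O(t^d(\log n)^d)$.
\item The function $\varphi^\infty$ is not affine on $B_t$. By stationarity,
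the probability is the expected proportion of $u\in B_1$ such that
$\varphi^\infty$ is not affine on $B(u,t)$. Outside the first event, such $u$
are within $t$ of one of at most $\#(\Pi\cap B_{\log n})^2$ hyperplanes. The
probability is therefore $O(t(\log n)^{2d})$.
\end{itemize}
On the remaining event, \eqref{eq:convex} gives
$|\nabla\tilde\varphi_n(0)-Z_d|\le t$. Both vectors belong to
$\Pi\cap B_{2\log n}$, so they are equal. In view of \eqref{eq:resc}, this is
the claim for $p=1$. For general $p$, use independent copies of $\Pi$ and a
union bound.\qed

\subsection{Proof of Theorem~\ref{thm:two}}

\emph{Step 1: reduction to a local average.} Put
\[
 R_1=(\log n)^{2/\alpha},\qquad R=R_1^2,\qquad L=R^4,\qquad
 \tilde\rho=\sqrt{R_1},\qquad \ell=C\log n .
\]
By \eqref{eq:couple} and Lemma~\ref{lem:local}, with probability tending to
one, $\tilde\varphi_n$ and $\varphi^L$ are $(R,\ell)$-allocations to $\Pi$.
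Moreover, on $B_R$,
\begin{equation}\label{eq:model}
 |\nabla\varphi^L(u)-u|\lesssim\log L\asymp\log\log n .
\end{equation}
Let $w=\tilde\varphi_n-\varphi^L$ and $h=\nabla w_{\tilde\rho}(0)$. Since
$|\nabla w|\le2\ell$, we have $|h|\le2\ell$. Lemma~\ref{lem:harm} with $R'=R/4$
gives, on $B_{R_1}$,
\[
 |\nabla w_{\tilde\rho}-h|\lesssim\ell R_1/R+\ell^2/\tilde\rho+1/R
 \lesssim\ell^2/\sqrt{R_1}.
\]
Also $|w-w_{\tilde\rho}|\le2\ell\tilde\rho$, and
$|\varphi^L(u+h)-\varphi^L(u)-h\cdot u|\lesssim\ell^2$. With
$\phi_2=\varphi^L(\cdot+h)$, it follows that
\[
 \osc_{B_{R_1}}(\tilde\varphi_n-\phi_2)\lesssim\ell^2\sqrt{R_1}
 =o(R_1^{5/6}).
\]
Both $\tilde\varphi_n$ and $\phi_2$ are $(R_1,R_1^\alpha)$-allocations to
$\Pi$, because $3\ell\le R_1^\alpha$. By Theorem~\ref{thm:rig}, their
difference has oscillation at most $1$ on $B_1$. Now \eqref{eq:convex} and
\eqref{eq:model} show that
\[
 \nabla\tilde\varphi_n(0)=h+O(\log\log n)
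 =\int\kappa_{\tilde\rho}(u)\big(\nabla\tilde\varphi_n(u)-u\big)\dd u
 +O(\log\log n).
\]
In Section~\ref{sub:unif}, choose $k$ to be the density of
$x+\eps_0H^{-1/2}U'$, where $U'\sim\kappa$ and $\eps_0$ is a small constant.
Put $\rho=\tilde\rho/(\eps_0s_n)$. Undoing the scaling gives
$T_n(x)-T(x)=m_\rho(x)+O(n^{-1/2}\log\log n)$. As
$\delta^2/\rho=o(n^{-1/2})$, Lemma~\ref{lem:lin} yields
\begin{equation}\label{eq:rep}
 T_n(x)-T(x)=\int\zeta_{x,\rho}\dd(\nu_n-\nu)+O_\PP(n^{-1/2}\log\log n).
\end{equation}

\emph{Step 2: the Bahadur representation.} With $t=|y-T(x)|$, the bounds
\eqref{eq:green} and \eqref{eq:zeta} give
$|\zeta_{x,\rho}(y)-I_x(y)|\lesssim\min(t^{-1},\rho t^{-2})$. On
$\{t\le n^{-1/2}\}$, this difference has $L^1(\nu)$ norm $O(n^{-1/2})$. On the
complement, its second moment is $O(\log(\rho\sqrt n))=O(\log\log n)$. Thus
\eqref{eq:rep} implies \eqref{eq:bahadur}.

\emph{Step 3: asymptotic normality.} Put $A_0=A(x)$, so that $\det A_0=a^2$.
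The decaying solution of \eqref{eq:adj} on $\RR^2$ with $A$ replaced by $A_0$
is
\[
 \vartheta^0(z)=\frac1{2\pi a}\int
 \frac{H(z-z')}{(z-z')\cdot H(z-z')}\,k_{x,\rho}(z')\dd z' .
\]
With $\mathbf n$ the outer normal, the function
$\vartheta=\zeta_{x,\rho}\circ T$ satisfies
\[
 \int_\X A\nabla(\vartheta-\vartheta^0)\cdot\nabla w
 =\int_\X(A_0-A)\nabla\vartheta^0\cdot\nabla w
 -\int_{\partial\X}(A_0\nabla\vartheta^0\cdot\mathbf n)\,w .
\]
The boundary datum is bounded uniformly in $\rho$, and
$|(A_0-A)\nabla\vartheta^0|\lesssim|z-x|^{-1}\in L^{3/2}(\X)$. Both $\vartheta$
and $\vartheta^0$ are bounded in $L^1(\X)$. The $W^{1,3/2}$ estimate for the
conormal problem and Sobolev embedding therefore give
$\|\vartheta-\vartheta^0\|_{L^2}\lesssim1$.

By the choice of $k$, the substitution $u=H^{1/2}(z-x)$ gives
$\vartheta^0=(2\pi a)^{-1}H^{1/2}u/|u|^2$ for $|u|\ge\rho$. For $|u|\le\rho$ we
have $|\vartheta^0|\lesssim1/\rho$. Since $f(z)\dd z=(a+O(|u|))\dd u$,
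\[
 \operatorname{Cov}_\nu(\zeta_{x,\rho})=\frac{\log(1/\rho)}{4\pi a}H
 +O(\sqrt{\log n})=\frac{\log n}{8\pi}\big(\Sigma(x)+o(1)\big).
\]
By \eqref{eq:zeta}, the covariances between the functions belonging to distinct
points $x_i$ are bounded. Also
$\|\zeta_{x,\rho}\|_\infty\lesssim1/\rho=o(\sqrt{n\log n})$. The
Lindeberg--Feller theorem applied to \eqref{eq:rep} completes the proof.\qed

\section*{References}
{\small
\begin{description}[font=\normalfont,itemsep=0pt,leftmargin=1.5em]
\item[] Ambrosio, L., Glaudo, F. and Trevisan, D. (2019). On the optimal map in
the 2-dimensional random matching problem. \emph{Discrete Contin. Dyn. Syst.}
39.
\item[] Ambrosio, L., Stra, F. and Trevisan, D. (2019). A PDE approach to a
2-dimensional matching problem. \emph{Probab. Theory Related Fields} 173.
\item[] Avellaneda, M. and Lin, F.-H. (1987). Compactness methods in the theory
of homogenization. \emph{Comm. Pure Appl. Math.} 40.
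\item[] Bahadur, R. R. (1966). A note on quantiles in large samples.
\emph{Ann. Math. Statist.} 37.
\item[] del Barrio, E., Gonz\'alez-Sanz, A., Loubes, J.-M. and
Rodr\'iguez-V\'itores, D. (2025). Distributional limit theory for optimal
transport. arXiv:2505.19104.
\item[] Bouchitt\'e, G., Jimenez, C. and Rajesh, M. (2007). A new $L^\infty$
estimate in optimal mass transport. \emph{Proc. Amer. Math. Soc.} 135.
\item[] Brenier, Y. (1991). Polar factorization and monotone rearrangement of
vector-valued functions. \emph{Comm. Pure Appl. Math.} 44.
\item[] Caffarelli, L. A. (1992, 1996). Boundary regularity of maps with convex
potentials, I and II. \emph{Comm. Pure Appl. Math.} 45; \emph{Ann. of Math.}
144.
\item[] Caracciolo, S.,Lucibello, C., Parisi, G. and Sicuro, G. (2014). Scaling
hypothesis for the Euclidean bipartite matching problem. \emph{Phys. Rev. E}
90.
\item[] Chen, S., Liu, J. and Wang, X.-J. (2021). Global regularity for the
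Monge--Amp\`ere equation with natural boundary condition. \emph{Ann. of Math.}
194.
\item[] Chernozhukov, V., Galichon, A., Hallin, M. and Henry, M. (2017).
Monge--Kantorovich depth, quantiles, ranks and signs. \emph{Ann. Statist.} 45.
\item[] Feng, S. (2026). Fluctuations of the quadratic matching cost on the
flat torus: dimensions five and higher. arXiv:2610.14304.
\item[] Feng, S. and Mordant, G. (2026). Fluctuations of the quadratic matching
cost on the flat torus: dimensions two, three and four. arXiv:2609.26597.
\item[] Garc\'ia Trillos, N. and Slep\v cev, D. (2015). On the rate of
convergence of empirical measures in $\infty$-transportation distance.
\emph{Canad. J. Math.} 67.
\item[] Ghosal, P. and Sen, B. (2022). Multivariate ranks and quantiles using
optimal transport: consistency, rates and nonparametric testing.
\emph{Ann. Statist.} 50.
\item[] Goldman, M. and Huesmann, M. (2022). A fluctuation result for the
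displacement in the optimal matching problem. \emph{Ann. Probab.} 50.
\item[] Goldman, M., Huesmann, M. and Otto, F. (2021). Quantitative
linearization results for the Monge--Amp\`ere equation. \emph{Comm. Pure Appl.
Math.} 74.
\item[] Gonz\'alez-Sanz, A., Sheng, S., Wu, B. and Avella Medina, M. (2026).
The influence function of transport-based quantiles. arXiv:2607.19080.
\item[] Hallin, M., del Barrio, E., Cuesta-Albertos, J. and Matr\'an, C.
(2021). Distribution and quantile functions, ranks and signs in dimension $d$:
a measure transportation approach. \emph{Ann. Statist.} 49.
\item[] Huesmann, M. and Sturm, K.-T. (2013). Optimal transport from Lebesgue
to Poisson. \emph{Ann. Probab.} 41.
\item[] Hundrieser, S., Klatt, M., Staudt, T. and Munk, A. (2022). A unifying
approach to distributional limits for empirical optimal transport.
arXiv:2202.12790.
\item[] Hundrieser, S., Mordant, G., Weitkamp, C. A. and Munk, A. (2023).
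Empirical optimal transport under estimated costs: distributional limits and
statistical applications. arXiv:2301.01287.
\item[] Kitagawa, J., M\'erigot, Q. and Thibert, B. (2019). Convergence of a
Newton algorithm for semi-discrete optimal transport. \emph{J. Eur. Math. Soc.}
21.
\item[] Kono, H. (2026). Central limit theorems for optimal transport
functionals. arXiv:2610.27857.
\item[] Krasovskii, Yu. P. (1967). Isolation of singularities of the Green's
function. \emph{Math. USSR Izv.} 1.
\item[] Manole, T., Balakrishnan, S., Niles-Weed, J. and Wasserman, L. (2023).
Central limit theorems for smooth optimal transport maps. arXiv:2312.12407.
\item[] Manole, T., Balakrishnan, S., Niles-Weed, J. and Wasserman, L. (2024).
Plugin estimation of smooth optimal transport maps. \emph{Ann. Statist.} 52.
\item[] Sadhu, R., Goldfeld, Z. and Kato, K. (2024). Stability and statistical
inference for semidiscrete optimal transport maps. \emph{Ann. Appl. Probab.}
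34.
\end{description}}

\appendix

\section{Proofs for Section~\ref{sec:rig}: Rigidity}\label{app:rig}

Write $T_i=\nabla\phi_i$, so that $\nabla w=T_1-T_2$. The cells of points of
$\Pi\cap B_{R/2}$ are disjoint, have volume at least $1/2$, and lie within
$\ell$ of their points. Hence
\begin{equation}\label{eq:count}
 \#(\Pi\cap B_{R/2}\cap B(x,r))\lesssim r^d\qquad\text{for }r\ge\ell .
\end{equation}
For any function $\zeta$ vanishing outside $B_{R/2}$, the volume condition
gives
\begin{equation}\label{eq:mass}
 \Big|\int_{B_R}\big(\zeta(T_1)-\zeta(T_2)\big)\Big|
 \le2R^{-2}\sum_{y\in\Pi}|\zeta(y)| .
\end{equation}

\subsection{Proof of Lemma~\ref{lem:harm}}

Let $\Gamma$ be the fundamental solution of $-\Delta$. Take
$\chi\in C_c^\infty(B_{R'})$ with $\chi=1$ on $B_{R'/2}$ and
$|\nabla^j\chi|\lesssim(R')^{-j}$. Put
$\zeta(z)=\chi(z)(\nabla\Gamma*\kappa_\rho)(x-z)$, so that
\[
 |\nabla^j\zeta(z)|\lesssim(\rho+|x-z|)^{1-d-j},\qquad j=0,1,2 .
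\]
By \eqref{eq:count}, the right side of \eqref{eq:mass} is
$O(R'/R^2)=O(1/R)$. Since $T_1(z)$ and $T_2(z)$ are within $\ell\le\rho$ of
$z$,
\[
 \big|\zeta(T_1(z))-\zeta(T_2(z))-\nabla\zeta(z)\cdot\nabla w(z)\big|
 \lesssim\frac{\ell\,|\nabla w(z)|}{(\rho+|x-z|)^{d+1}}\,
 \mathbf 1_{B_{R'+\ell}}(z).
\]
Thus $|\int\nabla\zeta\cdot\nabla w|$ is bounded by the right side of the
claim.

As $\kappa$ is radial, $\Gamma*\kappa_\rho=\Gamma$ outside $B_\rho$. Therefore
$-\Delta\zeta(z)=\nabla\kappa_\rho(x-z)-K(x,z)$, where $K$ collects the terms
containing derivatives of $\chi$. It vanishes unless $R'/2\le|z|\le R'$, and
$|K|+R'|\nabla_xK|\lesssim(R')^{-d-1}$. Integration by parts gives
\[
 \int\nabla\zeta\cdot\nabla w=\nabla w_\rho(x)-F(x),\qquad
 F(x)=\int K(x,z)\big(w(z)-w(0)\big)\dd z,
\]
and $F$ has the stated bounds.\qed

\subsection{Proof of Theorem~\ref{thm:rig}}

We write $s\preceq t$ if $s\le C\ell^Ct$ with $C=C(d)$. Take conjugates over
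$B_R$, and define
\[
 W(y)=\phi_2^*(y)-\phi_1^*(y),\qquad
 \mathfrak g(z)=W(T_1(z))-W(T_2(z)),\qquad
 \omega(x)=\osc_{\Pi\cap B(x,3\ell)}W .
\]
We have $z\cdot y-\phi_i^*(y)\le\phi_i(z)$, with equality if $y=T_i(z)$. This
gives
\begin{equation}\label{eq:sand}
 W(T_2(z))\le w(z)\le W(T_1(z))\qquad\text{for a.e.\ }z .
\end{equation}
Three facts follow. First, $\mathfrak g\ge0$. Second, for
$y\in\Pi\cap B_{R/2}$, the value $W(y)$ lies between $\inf w$ and $\sup w$.
Third, for $x\in B_{R/4}$, the values of $w$ on $B(x,2\ell)$ and those of $W$
on $\Pi\cap B(x,3\ell)$ lie in one interval of length $\omega(x)$.

The gap $\mathfrak g$ will serve as an energy density and $\omega$ as the size
of a gradient. The next lemma links the two.

\begin{lem}\label{lem:micro}
For $x\in B_{R/4}$,
\[
 (i)\quad\int_{B(x,\ell)}|\nabla w|\preceq\omega(x),\qquad\qquad
 (ii)\quad\omega(x)^2\preceq\int_{B(x,4\ell)}\mathfrak g .
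\]
\end{lem}

\begin{proof}
$(i)$ Let $y\ne y'$. On $B(x,\ell)\cap\{T_1=y,\,T_2=y'\}$, we have
\[
 W(y')-W(y)\le z\cdot(y-y')-\phi_2^*(y)+\phi_2^*(y')\le0 .
\]
So this set lies in a slab of width $\omega(x)/|y-y'|$, and it contributes at
most $C\ell^{d-1}\omega(x)$ to the integral. By \eqref{eq:count}, there are
$O(\ell^{2d})$ such pairs.

$(ii)$ Assume $\omega(x)>0$. Put $\Pi'=\Pi\cap B(x,5\ell)$ and
$\gamma=\omega(x)/\#\Pi'$. Let $y_+$ and $y_-$ maximize and minimize $W$ on
$\Pi\cap B(x,3\ell)$. Some interval $(t,t+\gamma)\subset[W(y_-),W(y_+)]$
contains no value of $W$ on $\Pi'$. Split $\Pi'$ into
$\Pi^+=\{W\ge t+\gamma\}$ and $\Pi^-=\{W\le t\}$, and set
\[
 q(z)=\max_{y\in\Pi^+}\big(z\cdot y-\phi_2^*(y)\big)
 -\max_{y\in\Pi^-}\big(z\cdot y-\phi_2^*(y)\big).
\]
This function is $10\ell$-Lipschitz. For a.e.\ $z\in B(x,4\ell)$, both $T_1(z)$
and $T_2(z)$ lie in $\Pi'$. Using $-\phi_1^*=-\phi_2^*+W$, we find
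\[
 T_2(z)\in\Pi^+\ \Rightarrow\ q(z)\ge0,\qquad\qquad
 T_1(z)\in\Pi^-\ \Rightarrow\ q(z)\le-\gamma .
\]
Hence $\mathfrak g\ge\gamma$ a.e.\ on $V=B(x,4\ell)\cap\{-\gamma<q<0\}$.

The truncation $\bar q$ of $q$ to $[-\gamma,0]$ equals $0$ on the $T_2$-cell of
$y_+$, and it equals $-\gamma$ on the $T_1$-cell of $y_-$. Both cells lie in
$B(x,4\ell)$ and have volume at least $1/2$. The $L^1$ Poincar\'e inequality on
this ball gives $\gamma\lesssim\ell\int|\nabla\bar q|\lesssim\ell^2|V|$.
Therefore $\int_V\mathfrak g\gtrsim\gamma^2/\ell^2$, and
$\#\Pi'\lesssim\ell^d$ finishes the proof.
\end{proof}

We now fix the scales
\[
 r=R^{1/(12(d+1))},\qquad\rho=r^{(d+1)/(d+2)},\qquad\eps=R^{-1/6},\qquad
 J=48(d+1)(d+2).
\]
They satisfy $\rho/r=r^d\rho^{-d-1}=r^{-1/(d+2)}$. For small $\alpha$ and large
$R$, we have $10\ell\le\rho$. Put $R_j=16^{-j-1}R$ and
\[
 M_j^2=\sup_{x\in B_{R_j}}r^{-d}\int_{B(x,r)}\mathfrak g,\qquad0\le j\le J .
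\]
Then $M_0^2\lesssim R$. Fix $j<J$ and $x\in B_{R_{j+1}}$. By
Lemma~\ref{lem:micro}$(ii)$ and Fubini's theorem,
\begin{equation}\label{eq:omega}
 r^{-d}\int_{B(z,6r)}\omega^2\preceq M_j^2\qquad
 \text{for all }z\in B_{3R_j/4}.
\end{equation}
Write $\|u\|^2=r^{-d}\int_{B(x,5r)}u^2$ and $t=w_\rho(x)$.

\emph{Step 1: a Caccioppoli inequality.} Let $\eta$ be a $(1/r)$-Lipschitz
cutoff with values in $[0,1]$ that equals $1$ on $B(x,2r)$ and vanishes outside
$B(x,3r)$. Apply \eqref{eq:mass} to $\zeta=\eta\,(W-t)$. Since $|W-t|\le R$,
its right side is $O(r^d/R)$. The integrand on its left side equals
\[
 \eta(T_1)\,\mathfrak g+\big(\eta(T_1)-\eta(T_2)\big)\big(W(T_2)-t\big).
\]
As $\mathfrak g\ge0$, we obtain
\[
 \int_{B(x,r)}\mathfrak g\lesssim
 \frac1r\int_{B(x,4r)}|\nabla w|\,|W(T_2)-t|+\frac{r^d}R .
\]
On $B(z,\ell)$ we have $|W(T_2)-t|\le|w(z)-t|+\omega(z)$. Average over such
balls, and use Lemma~\ref{lem:micro}$(i)$, Cauchy--Schwarz and
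\eqref{eq:omega}. This gives
\begin{equation}\label{eq:cacc}
 r^{-d}\int_{B(x,r)}\mathfrak g\preceq
 \frac{M_j}r\big(M_j+\|w-t\|\big)+\frac1R .
\end{equation}

\emph{Step 2: a bound for $\|w-t\|$.} Let $m=\lceil\rho/\ell\rceil$. For
$|u|\le\rho$, we have $|w(z+u)-w(z)|\le\sum_{i=0}^{m-1}\omega(z+iu/m)$. By
\eqref{eq:omega}, it follows that $\|w-w_\rho\|\preceq\rho M_j$.

Next apply Lemma~\ref{lem:harm} with $R'=R_j/2$, noting that
$B(x,5r)\subset B_{R'/4}$. The hypothesis of the theorem gives
$|F|\lesssim\eps$. The weight in that lemma varies by a bounded factor on balls
of radius $\ell$. So Lemma~\ref{lem:micro}$(i)$ lets us replace $|\nabla w|$ by
$\omega$, at the cost of a power of $\ell$. Cover the domain of integration by
balls of radius $r$ with bounded overlap. On each of them,
$\int\omega\preceq r^dM_j$ by \eqref{eq:omega}. The suprema of the weight over
these balls sum to $O(\rho^{-d-1})$. Hence
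\[
 \sup_{B(x,5r)}|\nabla w_\rho|\preceq\eps+r^d\rho^{-d-1}M_j .
\]
Together, the two bounds give $\|w-t\|/r\preceq r^{-1/(d+2)}M_j+\eps$.

\emph{Step 3: iteration.} Insert the last bound into \eqref{eq:cacc} and take
the supremum over $x$. Since $\eps M_j\le M_j^2/r+r\eps^2$ and $1/R\le\eps^2$,
\[
 M_{j+1}^2\le C\ell^C\big(r^{-1/(d+2)}M_j^2+r\eps^2\big).
\]
Choose $\alpha$ so small and $R_0$ so large that
$C\ell^Cr^{-1/(d+2)}\le r^{-1/(2d+4)}\le1/2$. As $r^{-J/(2d+4)}=R^{-2}$ and
$M_0^2\lesssim R$, we reach $M_J^2\preceq r\eps^2$ after $J$ steps. By
Lemma~\ref{lem:micro}$(ii)$,
\[
 \omega(0)^2\preceq r^dM_J^2\preceq r^{d+1}\eps^2=R^{-1/4}.
\]
Decreasing $\alpha$ and increasing $R_0$ if necessary, we conclude that
$\osc_{B_{2\ell}}w\le\omega(0)\le R^{-1/10}$.\qed

\section{Proofs for Section~\ref{sec:app}: Applications}\label{app:app}

\subsection{Proof of Corollary~\ref{cor:ci}}

By Theorem~\ref{thm:unif}, $\hat H=H(x)+O_\PP(\eps_n+\delta_n/\eps_n)$. So
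$\hat\Sigma$ is well defined with probability tending to one, and it is
consistent. The law of $|Z_d|$ has no atoms. The claim follows from
Theorems~\ref{thm:high} and~\ref{thm:two} and Slutsky's lemma.\qed

\subsection{Proof of Corollary~\ref{cor:cost}}

It suffices to work on the event $|\Theta_n-\Id|\le\eps:=Kn^{-1/2}$, for each
fixed $K$. Fix $y_*\in\Y$ and put
\[
 \bar\Theta=(1-C\eps)\Theta_n,\qquad S(y)=y_*+\bar\Theta(y-y_*).
\]
For $C$ large, convexity gives $S(\overline\Y)\subset\overline\Y$, and
$\|S-\mathrm{id}\|_{C^1(\Y)}\lesssim\eps$. Translating or dilating the target
does not change which assignment is optimal. Hence
$S\circ\hat T_n=\nabla\varphi'$ is the OT map from $\mu$ to $\nu'=S_\#\nu_n$.

Let $\Lambda'_\rho$ and $\Lambda_\rho$ be the linear terms for $\nu'$ and
$\nu_n$. Their difference at $x$ is $\int(\zeta\circ S-\zeta)\dd\nu_n$ with
$\zeta=\zeta_{x,\rho}$. By \eqref{eq:zeta} and
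$W_\infty(\nu_n,\nu)\lesssim\delta_n$,
\begin{equation}\label{eq:pert}
 \|\Lambda'_\rho-\Lambda_\rho\|_\infty\lesssim\eps\log n\lesssim\delta_n
 \qquad\text{for }\rho\ge\delta_n .
\end{equation}
Proposition~\ref{prop:sup} now gives the uniform rate.

To return to the original target points, fix $x$ and define near $x$
\[
 z'=x+\bar\Theta^{-\top}(z-x),\qquad
 \hat\varphi(z)=\varphi'(z')-S(T(x))\cdot z'+T(x)\cdot z .
\]
This function is convex and $\nabla\hat\varphi(z)=\hat T_n(z')$. In particular,
$\nabla\hat\varphi(x)=\hat T_n(x)$. Passing from $\varphi'$ to $\hat\varphi$
changes cell volumes by a factor $1+O(\eps)$. After rescaling, it changes
displacements by $O(\eps s_n)$, and the oscillation in Lemma~\ref{lem:local} by
$O(R\eps s_n)$.

Let $d\ge3$. For the $R$ used in the proof of Theorem~\ref{thm:high}, we have
$R\eps s_n\log n\to0$. So neither these changes nor \eqref{eq:pert} affect the
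conclusions of Lemma~\ref{lem:local} for that $R$. The proof of
Theorem~\ref{thm:high} thus applies to $\hat\varphi$, with the same coupling.
After rescaling, both $\hat T_n(x)$ and $T_n(x)$ equal $Z_d$ with probability
tending to one.

Let $d=2$. Then $\eps s_n=O(1)$, and Step~1 in the proof of
Theorem~\ref{thm:two} applies to $\hat\varphi$. The substitution $z\mapsto z'$
changes the averaging kernel by $O(\eps)$ in $L^1$. For the $\rho$ used there,
we obtain
\[
 \hat T_n(x)-T(x)=\Lambda'_\rho(x)+O_\PP(n^{-1/2}\log\log n).
\]
It remains to improve \eqref{eq:pert} at the interior point $x$. The gradient
of $\zeta\circ S-\zeta$ is $O(\eps(\rho+|y-T(x)|)^{-3})$. Replacing $\nu_n$ by
$\nu$ and expanding to first order therefore gives
\[
 \Lambda'_\rho(x)-\Lambda_\rho(x)
 =\int_\Y\nabla\zeta\cdot(S-\mathrm{id})\,g
 +O\big(\eps\delta_n/\rho+\eps^2/\rho\big).
\]
The function $\zeta$ is bounded in $L^1(\Y)$ and on $\partial\Y$, uniformly in
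$\rho$. Integration by parts shows that the right side is $O(\eps)$. Hence
\eqref{eq:rep}, and with it \eqref{eq:bahadur}, holds for $\hat T_n$.\qed

\section{Identification of the Poisson Allocation}\label{app:HS}

Let $d\ge3$. Huesmann and Sturm (2013) prove that, among the translation
equivariant couplings of Lebesgue measure and $\Pi$, exactly one minimizes the
mean quadratic cost per unit volume. Its cost is finite, and it is induced by a
map $S$ that is a function of $\Pi$. It therefore suffices to show that
$V=\nabla\varphi^\infty$ satisfies $\EE|V(0)|^2\le\EE|S(0)|^2$.

Put $\psi=\varphi^\infty-|\cdot|^2/2$. Combine \eqref{eq:cauchy},
Lemma~\ref{lem:local} with $R=L^{\alpha/4}$, and the Borel--Cantelli lemma.
This gives an almost surely finite $K$ with $|\psi(x)|\le K(1+|x|)^{5/6}$.

Let $\eta\ge0$ be Lipschitz and supported in $B_1$, with $\int\eta=1$, and put
$\eta_R=\eta(\cdot/R)$ for $R\ge1$. Both $S$ and $V$ have cells of unit volume.
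The argument for \eqref{eq:dual}, with $b(x,y)=|x-y|^2/2$, yields
\[
 \int\eta_R(V)|V-x|^2\dd x\le\int\eta_R(S)|S-x|^2\dd x
 +2\int\big(\eta_R(S)-\eta_R(V)\big)\psi\dd x .
\]
Put $\Delta(x)=|S(x)-x|+|V(x)-x|$. The last integrand vanishes unless $S(x)$ or
$V(x)$ lies in $B_R$. It is then at most a constant times
\[
 K\min(1,\Delta/R)\,(R+\Delta)^{5/6}\lesssim KR^{-1/6}\Delta .
\]
By stationarity, the integral of $\Delta$ over these $x$ has mean at most
$2|B_R|\,\EE\Delta(0)$. The last term is thus $o_\PP(R^d)$.

In the other two terms, replacing $\eta_R(V)$ and $\eta_R(S)$ by $\eta_R(x)$
costs $o(R^d)$ in $L^1(\PP)$, by stationarity and dominated convergence.
Dividing by $R^d$ and applying the mean ergodic theorem gives
$\EE|V(0)|^2\le\EE|S(0)|^2$.\qed

\end{document}
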